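# Optimal estimation of quasi-concave densities by linear programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Estimation of a density on $\mathbb R^d$, $d\ge2$, is considered under the sole shape constraint that its upper contour sets are convex. Under a mild restriction on the tails and the peak, which admits every Student density, the minimax risk in squared Hellinger distance is shown to be of exact order $n^{-4/7}$ in the plane and $n^{-2/(d+1)}$ for $d\ge3$. From dimension three on, quasi-concave densities can therefore be estimated at the same rate as log-concave ones. The rates are attained by an estimator that is itself quasi-concave, needs no tuning, and is consistent for every quasi-concave density. Although the constraint is not convex, for fixed $d$ the estimator requires only polynomially many arithmetic operations and one linear program of polynomial size.

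## 1. Introduction.

We determine how accurately a multivariate density can be estimated when the only constraint on its shape is convexity of its upper contour sets, and we show that this accuracy can be achieved by convex optimization.

Such densities are called quasi-concave. They close the hierarchy of $\rho$-concave densities, in which log-concavity is the case $\rho=0$ and quasi-concavity the case $\rho=-\infty$. Koenker and Mizera (2010) paired each finite $\rho$ with a Rényi entropy that makes the estimation problem convex, and put forward the quasi-concave class as the limit of this scheme. The subsequent theory has stayed near the log-concave end. Han and Wellner (2016) proved consistency of the Rényi estimators for $\rho>-1/(d+1)$, and Seregin and Wellner (2010) treated maximum likelihood for $\rho>-1/d$. For log-concave densities and $d\ge2$, the minimax squared Hellinger risk is at least of order $n^{-2/(d+1)}$, and maximum likelihood attains this up to logarithmic factors; see Kim and Samworth (2016) and Kur, Dagan and Rakhlin (2019).

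At $\rho=-\infty$ the likelihood is unbounded. Moreover, the class is not convex, and no monotone transformation of the density makes it so. On the line it suffices to search over the mode [Birgé (1997)]. In higher dimensions, estimation of convex contours goes back to Sager (1982) and Hartigan (1987). Polonik (1995) obtained $L_1$ rates for a density estimator assembled from such contours, and Tsybakov (1997) found optimal rates for a single contour. Closest to our problem are two more recent papers. Diakonikolas, Kane and Stewart (2017) approximated all contours by polytopes to get the total variation rate $n^{-2/(d+5)}$, up to logarithms, for log-concave densities, without an efficient algorithm. Mukherjee et al. (2024) studied least squares for quasi-convex regression and proved it rate optimal for $d\ge4$; they compute it by mixed-integer programming. For convex regression, a polynomial-time and nearly minimax estimator is due to Kur and Putterman (2022).

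Section 2 states the exact Hellinger rates, and Section 3 constructs the estimator. The construction rests on three facts. A crude lower confidence bound and its dilation about a mode bracket the density, up to a negligible error. Within this bracket, a local max–min rule reaches the optimal accuracy with no logarithmic loss, even in the critical dimension three. Finally, projection onto the quasi-concave functions in the bracket is, up to a constant factor, a *convex* problem in the gauge functions of the contour sets. Proofs are in Appendix A and computational details in Appendix B.

## 2. Quasi-concave densities and their minimax risk.

Throughout, $d\ge2$, and $c,C$ denote positive constants that depend only on $d$ unless stated otherwise. We write $|A|$ for Lebesgue measure, $B_r$ for the closed ball of radius $r$ about the origin, $\|\cdot\|$ for the norm of $L_2(\mathbb R^d)$, and $h(f,g)=\|\sqrt f-\sqrt g\|$. Quasi-concave densities are taken upper semicontinuous, with values in $[0,\infty]$; this changes them only on a null set. Put
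$$
q=\frac2{d+1},\qquad p=1+2q,\qquad 
\kappa=\min\Big\{q,\frac{2q}p\Big\}=\begin{cases}4/7,&d=2,\\ 2/(d+1),&d\ge3.\end{cases}
$$

### 2.1. Tails and peaks.

A quasi-concave density may spread its mass over arbitrarily many orders of magnitude of its values. We measure this spread by the affine invariant
$$
J(f)=\int_0^\infty\big(s\,|\{f\ge s\}|\big)^{(1-\kappa)/2}\,\frac{ds}s .
$$
Since $s|\{f\ge s\}|\le1$ and $\int|\{f\ge s\}|\,ds=1$, we have $J(f)\ge1$.

Finiteness of $J(f)$ is a weak requirement. It holds whenever $\int|x|^\epsilon f$ and $\int f^{1+\epsilon}$ are finite for some $\epsilon>0$, because these integrals bound multiples of $s|\{f\ge s\}|^{1+\epsilon/d}$ and $s^{1+\epsilon}|\{f\ge s\}|$, respectively. Jumps, algebraic poles and algebraic tails of any integrable order are all allowed.

### 2.2. The main result.

The data are $n\ge2d+2$ independent observations from $f$.

**Theorem 2.1.** *There is a randomized estimator $\hat f_n$, using no information about $f$, with the following properties.*

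(i) *It is always a quasi-concave density. It is computed by at most $n^{C}$ arithmetic operations and one linear program of size at most $n^{C}$.*

(ii) *For every quasi-concave density $f$,*
$$
E\,h^2(\hat f_n,f)\le C\,J(f)^2\,n^{-\kappa}.
$$

(iii) *For every quasi-concave density $f$, even one with $J(f)=\infty$, $E\,h^2(\hat f_n,f)\to0$.*

Arithmetic operations act on real numbers and include comparisons, roots and uniform random draws. No estimator, however costly, has a better rate.

**Theorem 2.2.** *Let $\mathcal Q(A)$ be the class of quasi-concave densities with $J(f)\le A$. There is $A_0$, depending only on $d$, such that for $A\ge A_0$,*
$$
c\,n^{-\kappa}\le\inf_{\tilde f_n}\ \sup_{f\in\mathcal Q(A)}E\,h^2(\tilde f_n,f)\le CA^2n^{-\kappa}.
$$

The exponent has a simple interpretation. Consider a staircase with $1/\eta$ convex steps of height $\eta$. A cap of thickness $D$ can be cut from a step without detection if $n\eta^2D^{(d+1)/2}$ is small. Such cuts cost $\eta D\asymp\eta^{1-2q}n^{-q}$ in squared error. For $d\ge4$ the worst case is a single jump. For $d=2$ it is the finest staircase that leaves room for the cuts, with $D\asymp\eta$. For $d=3$ all heights are equally bad, and the proof must avoid summing over them.

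### 2.3. The $\rho$-concave hierarchy.

For $\rho<0$, a density is $\rho$-concave if $f^\rho$ is convex.

**Corollary 2.1.** *Let $d\ge3$ and $-1/d<\rho\le0$. The minimax squared Hellinger risk over all $\rho$-concave densities is of exact order $n^{-2/(d+1)}$, with constants depending on $d$ and $\rho$. The single estimator $\hat f_n$ attains this order for every such $\rho$.*

Thus for $d\ge3$ the worst-case rate gives no reason to choose $\rho$ at all.

## 3. Brackets, gauges and convexity.

To lighten the notation, let the sample size be $2n$, and let $P_n,P_n'$ be the empirical measures of its two halves. We estimate the quasi-concave function $u=\sqrt f$, and write $K_t=\{u\ge t\}$. Following Bárány and Larman (1988), the *wet part* of a convex set $K$ is
$$
\operatorname{wet}(K,v)=\{x\in K:\ |K\cap H|\le v\text{ for some closed half-space }H\ni x\}.
$$

### 3.1. A lower envelope.

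Let $\delta=4n^{-1}\{(d+1)^2\log(2n+1)+\log(8n^2)\}$. Call a simplex with vertices in the first half of the sample a *data simplex*, and define
$$
\alpha(S)=\frac{\big(\sqrt{P_n(S)}-\sqrt\delta\big)_+}{\sqrt{|S|}},\qquad
L(x)=\min_{H\ni x}\ \max_{S\subset H}\alpha(S).\tag{3.1}
$$
Here $H$ ranges over closed half-spaces, $S$ over data simplices, and an empty maximum is zero. This is a confidence envelope in the spirit of Hengartner and Stark (1995) and Dümbgen (2003), built like Tukey's half-space depth.

**Proposition 3.1.** *The function $L$ takes finitely many values, and the sets $\Lambda_t=\{L\ge t\}$, $t>0$, are convex polytopes, possibly empty. There is an event $\Omega$, determined by $P_n$ and of probability at least $1-n^{-2}$, on which*

(i) $L\le u$;

(ii) *if $\eta>0$, $x\in K_t$ and $L(x)<t-\eta$, then $x\in\operatorname{wet}(K_t,C\delta/\eta^2)$.*

In particular, the error of $L$ has an observable bound on $\Omega$:
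$$
\|u-L\|^2\le1-\|L\|^2=:\hat\epsilon^{\,2}.\tag{3.2}
$$
If $\|L\|=0$ or $\|L\|>1$, we let $\hat f_n$ be uniform on the convex hull of the data. The rest of the construction assumes $0<\|L\|\le1$.

### 3.2. An upper bracket by dilation.

Let $M$ be the largest $t$ with $|\Lambda_t|>0$. From now on $L$ is replaced by $\min(L,M)$, a change on a null set. Choose $x_0$ in the interior of $\Lambda_M$ and put
$$
U(x)=L\Big(\frac{x_0+x}2\Big),\qquad u^\circ=\min(u,U).
$$
The contour sets of $U$ are those of $L$ enlarged by the factor two about $x_0$. Hence $L\le U$ and $\|U\|^2\le2^d$. On $\Omega$, the function $u^\circ$ is quasi-concave and lies between $L$ and $U$.

**Proposition 3.2.** *On $\Omega$, $\|u-u^\circ\|^2\le CJ(f)n^{-\kappa}$. This remains true, with $M=0$ and $U=0$, when $\|L\|=0$.*

Note that $x_0$ may be very close to the boundaries of the lower contour sets. The proof shows that passing to midpoints still gains a power of $n$, which absorbs the logarithm in $\delta$.

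### 3.3. Max–min smoothing.

Divide $(0,M]$ into the *layers* $\{t:2^k<|\Lambda_t|\le2^{k+1}\}$, $k\in\mathbb Z$. Finitely many are nonempty, and each is an interval $(a,b]$. Fix one, let $\ell=b-a$, and choose affine coordinates in which
$$
B_1\subset\Lambda_b\subset B_{d^2}.
$$
This is possible by Appendix B.1. For $t\in(a,b]$, the convex set $\Lambda_t$ contains $B_1$ and has volume at most $2|\Lambda_b|$. It therefore lies in $B_{R/3}$ for a constant $R=R(d)$, and so $\{U\ge t\}\subset B_R$. The symbol $|\cdot|$ keeps its original meaning; it equals $V$ times volume in the new coordinates, where $V\asymp2^k$. Put
$$
N=nV\ell^2,\qquad w(x)=\min\{1,(u(x)-a)_+/\ell\}.
$$

We estimate $w$ on $B_R$ from the second half of the sample. Let $\eta,\beta\in\{1,\frac12,\frac14,\dots\}$, to be thought of as guesses at the local error and the local radius of curvature. Set
$$
D=\beta^{-d/(d+1)}(N\eta^2)^{-q},\qquad r=\sqrt{\beta D},\tag{3.3}
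$$
and call $(\eta,\beta)$ *admissible* if $D\le\beta/16$. For an admissible pair, take a set $\Theta$ of unit vectors, at least $cD/r$ apart, that comes within $D/(r\sqrt d)$ of every unit vector. For $\theta,\theta'\in\Theta$ and integers $0\le i\le r/D$, consider the wedge
$$
W=x+\{v\in[-r,r]^d:\ \theta^\top v\ge-2D,\ \ \theta'^\top v\le(i-1)D\}.
$$
Define
$$
T_{\eta,\beta}(x)=\max_\theta\ \min_{\theta',i}\ \frac{\sqrt{P_n'(W)/|W|}-a}{\ell},\qquad
\hat w(x)=\max_{\eta,\beta}\{T_{\eta,\beta}(x)-\eta\},\tag{3.4}
$$
with $\hat w$ truncated to $[0,1]$, and $\hat w=0$ if no pair is admissible.

The max–min form comes from the block estimators of isotonic regression [Fokianos, Leucht and Neumann (2020), Deng and Zhang (2020)]. The sets resemble the wedgelets of Donoho (1999), and the scale-dependent correction follows the idea of Dümbgen and Spokoiny (2001).

Let $F$ be the sum over all layers of $\ell\hat w1_{B_R}$, each in its own coordinates, truncated pointwise to $[L,U]$.

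**Proposition 3.3.** *Conditionally on a first half-sample in $\Omega$, every layer satisfies, in its own coordinates,*
$$
E\int_{B_R}|\hat w-w|^p\,dx\le CN^{-q}.\tag{3.5}
$$
*Consequently, $E\|F-u^\circ\|^2\le CJ(f)^2n^{-\kappa}$.*

### 3.4. The convex formulation.

The function $F$ is accurate but need not be quasi-concave. Taking its quasi-concave envelope, as in Chen et al. (2021), preserves bounds in the supremum norm but not in $L_2$. We need a projection.

Move the origin to $x_0$. Let $\mathcal T$ be the grid obtained by dividing each gap between consecutive values of $L$, including zero, into $n$ equal parts. Let $\mathcal G$ be the class of upper semicontinuous quasi-concave functions $g$ with values in $\mathcal T$ and $L\le g\le U$. For a finite measure $\nu$ on the unit sphere, write
$$
\|g\|_\nu^2=\int\!\!\int_0^\infty g(z\omega)^2z^{d-1}\,dz\,\nu(d\omega).
$$
Surface measure gives the usual norm.

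Let $F^*$ be the nonincreasing rearrangement of $F$ along each ray, with respect to $z^{d-1}dz$; compare Chernozhukov, Fernández-Val and Galichon (2009). For $0<t\le M$, let $\lambda_t(\omega)$ and $z_t^*(\omega)$ be the radii of $\Lambda_t$ and $\{F^*\ge t\}$ in the direction $\omega$. Represent $g\in\mathcal G$ by the gauges of its contour sets,
$$
\gamma_t(x)=\inf\{s>0:\ g(x/s)\ge t\}.
$$
The contour sets are convex when each $\gamma_t$ is sublinear, and nested when $\gamma_t$ is nondecreasing in $t$. The bracket says that $1/2\le\lambda_t(\omega)\gamma_t(\omega)\le1$. All these constraints are convex in $\gamma$. Subject to them, we solve
$$
\Phi(\gamma)=\int\!\!\int_0^M\lambda_t(\omega)^{d+1}\int_{1/z_t^*(\omega)}^{\gamma_t(\omega)}\big(F^*(\omega/\zeta)-t\big)\,d\zeta\,dt\,\nu(d\omega)=\min_{g\in\mathcal G}!\tag{3.6}
$$

**Theorem 3.1.** *The functional $\Phi$ is convex, and for every $g\in\mathcal G$,*
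$$
2\Phi(\gamma)\le\|g-F^*\|_\nu^2\le2^{d+2}\Phi(\gamma).
$$
*Any solution $\hat g$ of (3.6) satisfies*
$$
\|\hat g-g\|_\nu\le\big(1+2^{(d+1)/2}\big)\|F-g\|_\nu\qquad\text{for all }g\in\mathcal G.
$$

When $\nu$ has finite support, (3.6) is a linear program and has a solution; see Appendix B.3.

### 3.5. The estimate.

Draw $m=n^{d+3}\operatorname{card}\mathcal T$ independent points from the density $U^2/\|U\|^2$, and let $\omega_1,\dots,\omega_m$ be their directions. Let $\nu$ give $\omega_i$ the mass
$$
\|U\|^2\Big/\Big(m\int_0^\infty U(z\omega_i)^2z^{d-1}\,dz\Big),\tag{3.7}
$$
and solve (3.6). Put $\tilde g=\hat g$ if $\|\hat g-L\|\le2\hat\epsilon$, and $\tilde g=L$ otherwise. The estimator of Theorem 2.1 is
$$
\hat f_n=\tilde g^2/\|\tilde g\|^2 .
$$

## 4. Extensions and conclusions.

The quasi-concave end of the hierarchy admits both an exact minimax theory and a convex formulation. The convexity comes from a change of variables in the contours, where for finite $\rho$ it comes from a transformation of the density's values.

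The result has limits. The degree of the polynomial in Theorem 2.1 grows with $d$, the constants have not been optimized, and we make no claim about practical performance. The envelope (3.1) relies on correct specification. In the plane we have not shown that $\hat f_n$ adapts to the faster rate available for log-concave densities.

Theorem 3.1 is deterministic and applies to any preliminary estimate inside a bracket of the form $(L,U)$. It may thus offer an alternative to mixed-integer programming in quasi-convex regression, once a suitable bracket is found for that model.

## Appendix A: Proofs

We use two standard facts about a convex body $K$. By John's theorem, there are affine coordinates in which $B_1\subset K\subset B_d$. If $S$ is a simplex of largest volume in $K$, with centroid at the origin, then $K\subset-dS$. We also put $\mu_j=4^j|K_{2^j}|$, so that
$$
\mu_j\le1,\qquad\sum_{j\in\mathbb Z}\mu_j^{(1-\kappa)/2}\le CJ(f).\tag{A.1}
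$$

**Proof of Proposition 3.1.** The description of $\Lambda_t$ is proved in Appendix B.1. Let $P$ be the distribution with density $f$. The relative deviation inequalities of Vapnik and Chervonenkis [Boucheron, Bousquet and Lugosi (2005), Theorem 5.1] state that each of
$$
\sup_S\frac{P(S)-P_n(S)}{\sqrt{P(S)}},\qquad\sup_S\frac{P_n(S)-P(S)}{\sqrt{P_n(S)}}
$$
exceeds $y$ with probability at most $4\Pi e^{-ny^2/4}$. Here $\Pi$ bounds the number of subsets that the class cuts from $2n$ points; for simplices, $\Pi\le(2n+1)^{(d+1)^2}$. Hence the event
$$
\Omega=\big\{\,|\sqrt{P_n(S)}-\sqrt{P(S)}|\le\sqrt\delta\ \text{ for all simplices }S\,\big\}
$$
has probability at least $1-n^{-2}$.

If $u(x)<t$, some closed half-space $H\ni x$ misses $K_t$. On $\Omega$, every $S\subset H$ has $\alpha(S)\le\sqrt{P(S)/|S|}\le t$. This proves (i).

For (ii), let $H$ attain the minimum in (3.1), and note that $\eta<t$. Suppose that $\eta^2|K_t\cap H|>C\delta$ with $C$ large. The set $K_t\cap H$ contains a simplex $S_0$ with $|S_0|\ge d^{-d}|K_t\cap H|$. Shrink $S_0$ by the factor $1/4$ toward each of its vertices. Each of these $d+1$ corners has probability at least $t^24^{-d}|S_0|>\delta$, so it contains an observation. The matrix of barycentric coordinates of these observations is within $1/2$ of the identity in the row-sum norm. They therefore span a data simplex $S\subset S_0$ with $|S|\ge2^{-d-1}|S_0|$. Then $L(x)\ge\alpha(S)\ge t-2\sqrt{\delta/|S|}\ge t-\eta$, a contradiction. ∎

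The first part of the next lemma is the rolling lemma of Schütt and Werner (1990); we include its short proof.

**Lemma A.1.** *Let $K$ be compact and convex, with $B_1\subset K\subset B_C$. Let $y_\omega$ be its boundary point in the direction $\omega$, and let $\beta(\omega)\le1$ be the largest radius, up to one, of a ball in $K$ that contains $y_\omega$.*

(i) *For $0\le s<1$ and any set $A$ of directions with surface measure $\sigma(A)$,*
$$
\int_A\beta(\omega)^{-s}\,d\omega\le C\sigma(A)^{1-s}/(1-s).
$$

(ii) *If $x=(1-\tau)y_\omega$ with $0<\tau\le1$, there are a unit vector $\theta$ and $\beta'\in[\max\{\beta(\omega),\tau\},1]$ such that*
$$
x+\{v:\ |v|^2\le\beta'\tau/2,\ \ \theta^\top v\ge-\tau/4\}\subset K .
$$

*Proof.* For $0<t<1$, the convex set $K'=\{y:y+B_t\subset K\}$ contains $(1-t)K$. For each $y\in\partial K'$, the ball $y+B_t$ touches $\partial K$ at a point where $\beta\ge t$, and $y$ is the projection of that point onto $K'$. The projection is a contraction. So the part of $\partial K$ where $\beta\ge t$ has area at least that of $\partial K'$, which is at least $(1-t)^{d-1}$ times that of $\partial K$. Radial projection onto the sphere is also a contraction outside $B_1$. Hence $\sigma\{\beta<t\}\le Ct$, and (i) follows by integration.

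For (ii), let $y_\omega+\beta\theta+B_\beta\subset K$, where $\beta=\beta(\omega)$. Its convex combination with $B_1$, with weights $1-\tau$ and $\tau$, is the ball of radius $\beta'=(1-\tau)\beta+\tau$ about $x+(\beta'-\tau)\theta$. This ball contains $x+v$ if $|v|^2-2(\beta'-\tau)\theta^\top v\le\tau(2\beta'-\tau)$. For the stated $v$, the left side is at most $\beta'\tau$, and the right side is at least $\beta'\tau$. ∎

The wet part of a ball has volume of order $v^q$. Midpoints do better.

**Lemma A.2.** *Let $q'=q+(d+1)^{-2}$. For every convex body $K$, every $x_0\in K$ and every $v>0$,*
$$
\big|\{x\in K:\ (x_0+x)/2\in\operatorname{wet}(K,v)\}\big|\le C|K|^{1-q'}v^{q'}.
$$

*Proof.* By affine invariance assume $B_1\subset K\subset B_d$. We may also assume that $v$ is small. Write $x=(1-\tau)y_\omega$. By Lemma A.1(ii), $K$ contains $x+Z$, where $Z$ is a centered ellipsoid with one semiaxis $\tau/4$ and the others $\sqrt{\beta'\tau}/4\ge\tau/4$. Thus $K$ contains the convex hull of $x_0$, $x$ and $(x_0+x)/2+Z/2$. This hull is symmetric about the midpoint, so any half-space containing the midpoint contains at least half of it. Every central hyperplane section of $Z$ has area at least $c\tau(\beta'\tau)^{(d-2)/2}$. If the midpoint is in the wet part, it follows that
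$$
\tau(\beta'\tau)^{(d-2)/2}\max\big\{|x-x_0|,\sqrt{\beta'\tau}\big\}\le Cv.\tag{A.2}
$$
In particular $\tau^d\le Cv$, so $|x|\ge1/2$.

Let $s=v^{1/(2d+2)}$. If $|x-x_0|\ge s$, then (A.2) gives $\tau\le C(v/s)^{2/d}\beta(\omega)^{-(d-2)/d}$. By Lemma A.1(i), these points have volume at most
$$
C(v/s)^{2/d}=Cv^{q+1/(d(d+1))}.
$$
The remaining points have directions in a set of measure at most $Cs^{d-1}$, and (A.2) gives $\tau\le Cv^q\beta(\omega)^{-(1-q)}$. Their volume is at most
$$
Cv^qs^{(d-1)q}=Cv^{q+(d-1)/(d+1)^2}.
$$
Both exponents are at least $q'$. ∎

**Proof of Proposition 3.2.** Let $A_j=\{2^j\le u<2^{j+1}\}$ and $V_j=|K_{2^{j-1}}|$. Suppose that $x\in A_j$ and $u(x)-U(x)>\eta$. Choose a multiple $t$ of $\eta/4$ with $u(x)-\eta/2<t\le u(x)-\eta/4$. Then
$$
2^{j-1}<t<2^{j+1},\qquad x\in K_{t+\eta/4},\qquad U(x)<t-\eta/2.
$$
There are at most $C2^j/\eta$ such levels $t$. We claim that the points $x$ assigned to each have volume at most $CV_j^{1-q'}(\delta/\eta^2)^{q'}$.

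If $t\le M$, then $x_0\in K_t$, and Proposition 3.1(ii) puts $(x_0+x)/2$ in $\operatorname{wet}(K_t,C\delta/\eta^2)$. The claim follows from Lemma A.2. If $t>M$, the same proposition puts almost every point of $K_{t+\eta/4}$ in $\operatorname{wet}(K_{t+\eta/4},C\delta/\eta^2)$. Taking a point near the center of the John ellipsoid gives $|K_{t+\eta/4}|\le C\delta/\eta^2$. Since also $|K_{t+\eta/4}|\le V_j$ and $q'<1$, the claim follows again.

With $\eta=2^jy$ and $0<y<2$, we have shown that
$$
|A_j\cap\{u-U>2^jy\}|\le CV_j\min\big\{1,\ y^{-1-2q'}(\delta/\mu_{j-1})^{q'}\big\}.
$$
Since $q'>q$, we can fix $\kappa'$ with
$$
\kappa<\kappa'<\min\{q',\ 2q'/(1+2q'),\ (1+\kappa)/2\}.
$$
Use $\min(1,z)\le z^{\kappa'/q'}$ and integrate against $2\cdot4^jy\,dy$. The integral converges at zero, and gives $\int_{A_j}(u-U)_+^2\le C\delta^{\kappa'}\mu_{j-1}^{1-\kappa'}$. Now sum over $j$, using (A.1) and $\delta^{\kappa'}\le Cn^{-\kappa}$. ∎

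The next lemma is what removes the logarithm in dimension three. It charges each contour once, whatever the sizes of the errors near it.

**Lemma A.3.** *Let $w:[0,R]\to[0,1]$ be nonincreasing. For $0<s<1$, let $z_s$ be such that $w\ge s$ to its left and $w<s$ to its right. Let $e$ and $A$ be nonnegative measurable functions. Suppose that each $z$ has an open interval $I(z)\subset(0,1)$, of length $e(z)$ and with endpoint $w(z)$, such that*
$$
|z-z_s|\,e(z)^{2q}\le A(s)\qquad\text{for all }s\in I(z).
$$
*Then $\int_0^Re(z)^p\,dz\le2p\int_0^1A(s)\,ds$.*

*Proof.* Put $\phi_s(z)=|w(z)-s|^{2q}$. Then
$$
e(z)^p=p\int_{I(z)}\phi_s(z)\,ds\le p\int_0^1\phi_s(z)\,1\{|z-z_s|\phi_s(z)\le A(s)\}\,ds.
$$
On either side of $z_s$, the function $\phi_s$ is nondecreasing in $|z-z_s|$. If the indicator equals one at $z$, the integral of $\phi_s$ between $z$ and $z_s$ is therefore at most $A(s)$. So each side contributes at most $A(s)$ to the integral in $z$. ∎

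**Proof of Proposition 3.3.** We may assume $N\ge1$ in proving (3.5). For $0<s\le1$ let
$$
G_s=K_{a+\ell s}\cap B_{R+d}.
$$
On $\Omega$ these convex sets contain $B_1$. Write $z_s(\omega)$ for their radii and $\beta_s(\omega)$ for the function in Lemma A.1. All wedges with $x\in B_R$ lie in $B_{R+d}$. Put $D_0(y)=(Ny^2)^{-q}$.

*Step 1: A single wedge.* Fix an admissible pair and let $\epsilon=D/r\le1/4$. Rescale the cube to $[-1,1]^d$ and consider the part of the wedge in the unit ball. By rotational symmetry, its volume is at least that of the slab $-2\epsilon\le v_1\le(i-1)\epsilon$ in the ball, hence at least $c(i+1)\epsilon$. It also contains the sector $\{\theta^\top v\ge0\ge\theta'^\top v\}$ of the ball, apart from a slab of width $\epsilon$. So its volume is also at least $c|\theta-\theta'|-C\epsilon$. Together these bounds give
$$
|W|\ge cVr^{d-1}D\,\big(i+1+|\theta-\theta'|/\epsilon\big).
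$$
By (3.3), $N\eta^2r^{d-1}D=\beta^{-1/2}$.

Kullback–Leibler divergence dominates squared Hellinger distance. Chernoff's bound therefore shows that $\sqrt{P_n'(W)}$ deviates from $\sqrt{P(W)}$ by more than $y$, in a given direction, with probability at most $e^{-ny^2}$. Let $Z(W)$ be the ratio in (3.4). If $W\cap G_s$ is null, then
$$
\Pr\{Z(W)>s+y\}\le\exp\big\{-c\beta^{-1/2}(y/\eta)^2(i+1+|\theta-\theta'|/\epsilon)\big\}.\tag{A.3}
$$
If $W\subset G_s$, the same bound holds for $\Pr\{Z(W)<s-y\}$. The separation of $\Theta$ gives
$$
\sum_{\theta\in\Theta}e^{-c|\theta-\theta'|/\epsilon}\le C\qquad\text{for every }\theta'.\tag{A.4}
$$

*Step 2: Underestimation.* Fix $x=z\omega\in B_R$ with $w(x)>0$. Say that $\eta$ *fits* $G_s$ if, for some admissible $(\eta,\beta)$ and some unit vector $\theta_0$,
$$
x+\{v\in[-r,r]^d:\ \theta_0^\top v\ge-3D\}\subset G_s.
$$
If so, take the $\theta\in\Theta$ nearest to $\theta_0$. All wedges with this $\theta$ lie in $G_s$. Summing the lower-tail form of (A.3) over $\theta'$ and $i$ gives
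$$
\Pr\{T_{\eta,\beta}(x)<s-y\eta\}\le Ce^{-cy^2},\qquad y\ge1.
$$
Let $\eta(x)$ be the smallest $\eta\in\{1,\frac12,\dots\}$ such that either $\eta\ge w(x)$ or $\eta$ fits $G_{w(x)-\eta}$. It exists because only finitely many pairs are admissible. In either case,
$$
E\,(w(x)-\hat w(x))_+^p\le C\eta(x)^p.
$$

Let $e=\eta(x)/2$. Then $e<w(x)$, and $e$ fits none of the sets $G_s$ with $w(x)-e<s<w(x)$. For such an $s$, write $z=(1-\tau)z_s(\omega)$. We claim that
$$
\tau\le64d\,\beta_s(\omega)^{-d/(d+1)}D_0(e).
$$
If not, take $\beta'$ from Lemma A.1(ii) and a dyadic $\beta\in(\beta'/2,\beta']$. The pair $(e,\beta)$ then has $D\le\tau/(32d)$. Consequently $D\le\beta/16$, $dr^2\le\beta'\tau/2$ and $3D\le\tau/4$. So $e$ fits $G_s$, a contradiction.

Lemma A.3 now applies on each ray, with $A(s)=CN^{-q}\beta_s(\omega)^{-d/(d+1)}$, and with $e=0$ where $w=0$. Integrating over $\omega$ by Lemma A.1(i) yields
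$$
E\int_{B_R}(w-\hat w)_+^p\le CN^{-q}.
$$

*Step 3: Overestimation.* Fix $x\in B_R$ with $w(x)<1$. For $0<y\le1-w(x)$, let $s=w(x)+y$ and $\Delta(y)=\operatorname{dist}(x,G_s)>0$. There is a unit vector $\theta_0$ with $\theta_0^\top v\ge\Delta(y)$ on $G_s-x$. Given an admissible pair, take the $\theta'\in\Theta$ nearest to $\theta_0$, and $i=\lfloor\min\{\Delta(y),r\}/D\rfloor$. For every $\theta$, the resulting wedge meets $G_s$ in a null set. By (A.3) and (A.4),
$$
\Pr\{T_{\eta,\beta}(x)-\eta>w(x)+2y\}\le C\exp\{-c\beta^{-1/2}(1+y/\eta)^2(i+1)\}.\tag{A.5}
$$
Put $\xi=\min\{\Delta(y)/D_0(y),\,D_0(y)^{-1/2}\}$. From (3.3),
$$
i+1\ge\min\{\Delta(y),r\}/D\ge\xi\beta\min\{(\eta/y)^q,(\eta/y)^{2q}\}.
$$
Since $i+1\ge(i+1)^{1/4}$, the right side of (A.5) is at most
$$
C\exp\big\{-c\,\xi^{1/4}\beta^{-1/4}\max(\eta/y,\,y/\eta)^{q/4}\big\}.
$$
Use $e^{-t}\le Ct^{-4(d+5)}$ and sum the geometric series in $\eta$ and $\beta$. This gives
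$$
\Pr\{\hat w(x)>w(x)+2y\}\le C\xi^{-(d+5)}.\tag{A.6}
$$

The function $\Delta$ is nondecreasing and $D_0$ is decreasing. Let $e(x)$ be the supremum of the $y\le1-w(x)$ with $\Delta(y)\le D_0(y)$. For $y>e(x)$ we have $\Delta(y)\ge D_0(e(x))$. As $q(d+5)=2p$, the bound (A.6) is then at most
$$
C(e(x)/y)^{4p}+C(N^{-1/2}/y)^{2p}.
$$
Therefore $E(\hat w(x)-w(x))_+^p\le C\{e(x)^p+N^{-p/2}\}$.

For $w(x)<s<w(x)+e(x)$, we have $\operatorname{dist}(x,G_s)\le D_0(e(x))$. Since $B_1\subset G_s$, this implies $x\in\{1+D_0(e(x))\}G_s$. With $x=z\omega$, it follows that $|z-z_s(\omega)|\,e(x)^{2q}\le CN^{-q}$. Lemma A.3 gives $\int_{B_R}e^p\le CN^{-q}$. Since $p/2>q$, (3.5) is proved.

*Step 4: Summing the layers.* If $d\ge3$, then $p\le2$ and $|\hat w-w|^2\le|\hat w-w|^p$. If $d=2$, use Hölder's inequality. Either way, $E\int_{B_R}|\hat w-w|^2\le CN^{-\kappa}$. In the original coordinates,
$$
E\|\ell(\hat w-w)1_{B_R}\|^2\le CV\ell^2N^{-\kappa}\le C(2^kb^2)^{1-\kappa}n^{-\kappa}.
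$$
Layers with $2^j\le b<2^{j+1}$ have $2^k<|\Lambda_b|\le|K_{2^j}|$. The sum of $(2^kb^2)^{(1-\kappa)/2}$ over these layers is thus at most $C\mu_j^{(1-\kappa)/2}$.

The sum of $\ell w1_{B_R}$ over all layers lies between $u^\circ$ and $u$, because $\{U\ge t\}\subset B_R$ within each layer. Its truncation to $[L,U]$ is therefore $u^\circ$. Truncation is a pointwise contraction, so Minkowski's inequality and (A.1) finish the proof. ∎

**Proof of Theorem 3.1.** The inner integral in (3.6) is convex in its upper limit, because $F^*(\omega/\zeta)$ is nondecreasing in $\zeta$.

The functions $L$, $U$ and all $g\in\mathcal G$ are nonincreasing along rays. Hence $L\le F^*\le U$, and both $z_t^*$ and $1/\gamma_t$ lie in $[\lambda_t,2\lambda_t]$. At each point, $(g-F^*)^2$ is twice the integral of $|F^*-t|$ over the levels $t$ between $g$ and $F^*$. By Fubini's theorem,
$$
\|g-F^*\|_\nu^2=2\int\!\!\int_0^M\int_{1/\gamma_t(\omega)}^{z_t^*(\omega)}\big(F^*(z\omega)-t\big)z^{d-1}\,dz\,dt\,\nu(d\omega).
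$$
In the inner integral the sign of the integrand agrees with the orientation. The substitution $\zeta=1/z$ turns the weight $z^{d-1}$ into $z^{d+1}$, which lies between $\lambda_t^{d+1}$ and $(2\lambda_t)^{d+1}$. This proves the two inequalities.

They imply $\|\hat g-F^*\|_\nu\le2^{(d+1)/2}\|g-F^*\|_\nu$. The Hardy–Littlewood rearrangement inequality on each ray gives $\|g-F^*\|_\nu\le\|g-F\|_\nu$. The triangle inequality completes the proof. ∎

**Proof of Theorem 2.1.** The estimate is quasi-concave by construction, and its cost is bounded in Appendix B. In proving (ii) we may take $n$ large. Since $h^2\le2$, events of probability $O(1/n)$ may be ignored. Condition on a first half-sample in $\Omega$. If $\|L\|=0$, Proposition 3.2 gives $1\le CJ(f)n^{-\kappa}$, which suffices. Otherwise (3.2) and the definition of $\tilde g$ give
$$
h(\hat f_n,f)\le2\|\tilde g-u\|\le2\min\{\|\hat g-u\|,\,3\hat\epsilon\}.\tag{A.7}
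$$
Indeed, $\hat g$ is discarded only when $\|\hat g-u\|>\hat\epsilon\ge\|L-u\|$.

Let $g_0$ be $u^\circ$ rounded down to $\mathcal T$. Then $g_0\in\mathcal G$ and $0\le u^\circ-g_0\le U/n$. By (3.7), if $|\psi|\le U$ and $\psi$ is independent of the rays, then $\|\psi\|_\nu^2$ is an average of $m$ independent variables in $[0,\|U\|^2]$ with mean $\|\psi\|^2$. Theorem 3.1 and Proposition 3.3 therefore give
$$
E\|\hat g-g_0\|_\nu^2\le CE\|F-g_0\|^2\le CJ(f)^2n^{-\kappa}.\tag{A.8}
$$

It remains to pass from $\|\cdot\|_\nu$ to $\|\cdot\|$. Write $\mathcal T=\{0=t_0<t_1<\cdots\}$. For each $l\ge1$, put $2\Lambda_{t_l}$ in John position and cut it by a grid of cubes of side $c/n$. Any convex subset of it lies between two unions of cells whose volumes differ by at most $|2\Lambda_{t_l}|/n$. Apply this to each term of
$$
g^2=\sum_l(t_l^2-t_{l-1}^2)1\{g\ge t_l\}.
$$
We find that $\mathcal G$ is covered by at most $\exp(Cn^d\operatorname{card}\mathcal T)$ brackets $0\le g^-\le g^+\le U$, each with $\|g^+-g^-\|^2\le\|U\|^2/n$.

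For each bracket let $\psi(x)$ be the distance from $g_0(x)$ to $[g^-(x),g^+(x)]$. Hoeffding's inequality and the choice of $m$ show that, with probability at least $1-1/n$, all these functions satisfy $\|\psi\|^2\le\|\psi\|_\nu^2+\|U\|^2/n$. For $g$ in the bracket, $\psi\le|g-g_0|\le\psi+g^+-g^-$. On this event, then,
$$
\|\hat g-g_0\|\le\|\hat g-g_0\|_\nu+2\|U\|/\sqrt n .
$$
Together with (A.7), (A.8) and Proposition 3.2, this proves (ii).

For (iii), almost every $x$ is interior to $K_t$ for all rational $t\in(0,u(x))$. Half-spaces containing such an $x$ cut from $K_t$ a volume bounded away from zero. Proposition 3.1 therefore gives $E[1_\Omega\{u(x)^2-L(x)^2\}]\to0$ for the function (3.1). By dominated convergence, $E[1_\Omega\hat\epsilon^{\,2}]\to0$. On $\Omega$ we have $h(\hat f_n,f)\le6\hat\epsilon$, by (A.7) if $\|L\|>0$ and trivially otherwise. ∎

**Proof of Theorem 2.2.** The upper bound is Theorem 2.1. For the lower bound we stack copies of the usual cap construction for convex sets, used for instance by Kim and Samworth (2016).

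Let $1/\eta$ be an integer, and let $0<\epsilon\le\eta$ be small. For $1\le k\le1/\eta$, take the ball of radius $1-k\eta/2$. In it choose disjoint congruent caps of height $\epsilon/2$, arranged in pairs, whose number is of order $\epsilon^{-(d-1)/2}$. Each cap has volume of order $\epsilon^{(d+1)/2}$ and lies outside the next ball. Let $D_k$ be the $k$th ball with one cap of each pair removed. The sets $D_k$ are convex and nested, so
$$
f\ \propto\ 1_{B_1}+\eta\sum_k1_{D_k}
$$
is quasi-concave. The normalizing constant does not depend on the choice of caps. Also $f\le2/|B_1|$ and $f$ vanishes off $B_1$, so $J(f)\le A_0$.

These densities form a hypercube whose dimension is of order $\eta^{-1}\epsilon^{-(d-1)/2}$. Different coordinates act on disjoint sets, and changing one coordinate gives $h^2\asymp\eta^2\epsilon^{(d+1)/2}$. If this is at most $1/n$, Assouad's lemma [Tsybakov (2009), Theorem 2.12] shows that any estimator misjudges, in expectation, a fixed fraction of the coordinates at some vertex. Its maximal risk is then at least $c\eta\epsilon$. The choices $\epsilon=\eta\asymp n^{-2/(d+5)}$ and $\eta=1$, $\epsilon\asymp n^{-2/(d+1)}$ give the lower bounds $cn^{-4/(d+5)}$ and $cn^{-2/(d+1)}$. The larger is of order $n^{-\kappa}$. ∎

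**Proof of Corollary 2.1.** Each class contains the log-concave densities, for which the lower bound $cn^{-2/(d+1)}$ is due to Kim and Samworth (2016). For the upper bound we may assume $\rho<0$, and it suffices to bound $J(f)$. Constants now depend on $\rho$ as well.

Suppose that $f(x_1)\ge2t$ and $s\le t$. By convexity of $f^\rho$, the set $\{f\ge s\}$ lies in the dilation of $\{f\ge t\}$ about $x_1$ by the factor $(s/t)^\rho/(1-2^\rho)$. Hence
$$
s|\{f\ge s\}|\le C(s/t)^{1+\rho d}.
$$
Since $1+\rho d>0$, the density is bounded; otherwise we could let $t\to\infty$. Taking $t=\sup f/3$ gives $J(f)\le C$. ∎

## Appendix B: Computational details

In fixed dimension, the vertices, facets, volume and a triangulation of a polytope can be found in polynomially many operations. We use this repeatedly.

### B.1. The envelope.

There are at most $n^{d+1}$ data simplices, and almost surely the data are in general position. Fix $t>0$, and call a data simplex *heavy* if $\alpha(S)\ge t$. If there is none, $\Lambda_t$ is empty.

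Otherwise, $L(x)<t$ exactly when $x$ lies in a closed half-space containing no heavy simplex. Because there are finitely many simplices, "closed" may be replaced by "open". Thus $\Lambda_t$ is the intersection of all closed half-spaces that contain a vertex of every heavy simplex.

The convex hull of the observations in such a half-space is itself an intersection of half-spaces bounded by hyperplanes through $d$ observations. Each of these again contains a vertex of every heavy simplex. So only these $O(n^d)$ half-spaces need to be examined, and $\Lambda_t$ is a polytope in the convex hull of the data.

To obtain the coordinates of a layer, find a largest simplex with vertices among those of $\Lambda_b$, and map it to a centered regular simplex of inradius one. Then $B_1\subset\Lambda_b\subset B_{d^2}$.

### B.2. The smoothing step.

Since $\|L\|\le1$, every layer has $N\le Cn$. Admissibility forces $\eta\ge N^{-1/2}$ and $\beta\ge N^{-q}$, and (3.3) gives $r/D\le N^{q/2}$. So there are polynomially many wedge shapes. Each is a polytope whose volume does not depend on $x$.

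As $x$ moves along a ray, an observation enters and leaves a given wedge at most once. Hence $F$ is a step function on each ray, with polynomially many steps, and $F^*$ is found by sorting them. The density $U^2/\|U\|^2$ is a finite mixture of uniform densities on polytopes, and can be sampled by triangulation.

### B.3. The linear program.

For positive $t\in\mathcal T$ and $i\le m$, introduce variables $\gamma_{ti}\in\mathbb R$ and $\xi_{ti}\in\mathbb R^d$, subject to
$$
\xi_{ti}^\top\omega_i=\gamma_{ti},\qquad\xi_{ti}^\top\omega_j\le\gamma_{tj}\ \ (j\le m),\qquad\xi_{ti}^\top y\le1\ \ (y\text{ a vertex of }\Lambda_t),
$$
$$
\tfrac12\le\lambda_t(\omega_i)\gamma_{ti}\le1,\qquad\gamma_{si}\le\gamma_{ti}\ \ (s<t).
$$
Every $g\in\mathcal G$ supplies a feasible point, namely the values and subgradients of its gauges.

Conversely, given a feasible point, let $\Gamma_t$ be the convex hull of $\Lambda_t$ and the points $\omega_i/\gamma_{ti}$. These polytopes are nested and lie between $\Lambda_t$ and $2\Lambda_t$. The inequality $\xi_{ti}^\top y\le1$ holds on $\Gamma_t$, with equality at $\omega_i/\gamma_{ti}$. So the gauge of $\Gamma_t$ at $\omega_i$ is exactly $\gamma_{ti}$, and the $\Gamma_t$ are the contour sets of a member of $\mathcal G$.

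Since $F^*$ is a step function on each ray, $\Phi$ is a sum of piecewise linear convex functions of the individual $\gamma_{ti}$, with polynomially many pieces. Problem (3.6) is therefore a linear program of polynomial size. It is feasible because $L\in\mathcal G$, and its objective is nonnegative, so it has a solution. Finally, $\|L\|^2$, $\|\hat g\|^2$ and $\|\hat g-L\|^2$ are linear combinations of the volumes of the polytopes $\Lambda_s$, $\Gamma_t$ and $\Lambda_s\cap\Gamma_t$.
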